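# Sharp projection inequalities without symmetrization: zonotopes and the k-plane transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Rogers–Brascamp–Lieb–Luttinger extremal problem for every family of surjective linear maps $\mathbb R^n\to\mathbb R^{n-1}$, with no symmetry hypothesis. Projections of a zonotope are maximizers, and generically they are the only ones. As a consequence, Petty's projection inequality holds for the shadows of arbitrary compact sets. The same method proves the Baernstein–Loss conjecture on the norm of the $k$-plane transform for all $k$ and all $1<q\le 1+n/2$, and for all integers $q\le n+1$ when $k\le n-2$.

## 1. Background and results

### 1.1 Maximizers without symmetry

Given surjective linear maps $L_1,\dots,L_m:\mathbb R^n\to\mathbb R^d$ and $e\in(0,\infty)^m$, put
$$\Lambda(\mathbf E)=\int_{\mathbb R^n}\prod_j 1_{E_j}(L_jx)\,dx,\qquad \Theta(e)=\sup_{|E_j|=e_j}\Lambda(\mathbf E).$$
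Call $e$ *admissible* if $\Theta(e')<\Theta(e)$ whenever $e'\le e$ and $e'\ne e$.

Balls are maximizers if $d=1$, or if the data have a diagonal $\mathrm{SL}(d)$ symmetry (Rogers; Brascamp–Lieb–Luttinger [BLL]). For uniqueness in that setting, see [Bu, CO]. For coordinate projections, boxes are maximizers [BT].

Christ and Maldague [CM] asked what survives without symmetry. For four maps $\mathbb R^4\to\mathbb R^2$ with a partial symmetry, they proved that maximizers exist, and that symmetrized maximizers are convex for small perturbations of symmetric data. They conjectured that for generic data maximizers exist and are convex (Conjecture 5) but are not ellipsoids (Conjecture 1). They also asked about uniqueness (Question 7).

We answer these questions for all data with $d=n-1\ge1$. Let $v_j$ span $\ker L_j$, normalized by $|v_j|^2=\det(L_jL_j^T)$. Assume that the $v_j$ span $\mathbb R^n$; otherwise $\Theta=\infty$ by scaling. For $\lambda\in[0,\infty)^m$ define
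$$Z_\lambda=\sum_j\lambda_j[0,v_j],\qquad V(\lambda)=|Z_\lambda|=\sum_{j_1<\dots<j_n}|\det(v_{j_1},\dots,v_{j_n})|\,\lambda_{j_1}\cdots\lambda_{j_n}.$$
Then $\partial_jV(\lambda)=|L_jZ_\lambda|$. A spanning set of vectors is *irreducible* if it is not contained in $W_1\cup W_2$ for any nontrivial splitting $\mathbb R^n=W_1\oplus W_2$.

**Theorem A.**

1. For every $e$, the supremum $\Theta(e)$ is attained by convex sets, and
$$\Theta(e)^{n-1}=\min_{\lambda\ge0,\ V(\lambda)>0}\frac{(\lambda\cdot e/n)^n}{V(\lambda)}.$$
2. The tuple $e$ is admissible if and only if $e=\nabla V(\lambda)$ for some $\lambda\ge0$ with $V(\lambda)>0$. In that case the maximizers consisting of convex sets are, up to null sets, exactly
$$E_j=L_j(Z_\lambda+x),\qquad x\in\mathbb R^n. \tag{1}$$
In particular, for $n\ge3$ no maximizer consists of ellipsoids.
3. If moreover $\{v_j:\lambda_j>0\}$ is irreducible, then every maximizer has the form (1). If the $v_j$ are irreducible and pairwise nonparallel, this holds on an open set of $e$ that is dense in the admissible set.

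The last hypothesis holds for any $m>n$ maps in general position. For example, if $m=n+1$ and $v_{n+1}$ is the sum of the standard basis vectors $v_1,\dots,v_n$, then
$$\Theta(1,\dots,1)=(n+1)\,n^{-n/(n-1)}.$$
For $n=2$ this is the Riesz–Sobolev value $3/4$. For $n=3$ the maximizer consists of four hexagons.

### 1.2 Shadows of arbitrary sets

Let $A\subset\mathbb R^n$ be measurable. If $u_1,\dots,u_k$ are independent with span $N$, put
$$\sigma_A(u_1,\dots,u_k)=|u_1\wedge\dots\wedge u_k|\cdot\big|\{y\in N^\perp: |A\cap(y+N)|>0\}\big|.$$
Put $\sigma_A=0$ for dependent vectors. For compact $A$ and a unit vector $u$, we have $\sigma_A(u)\le|P_{u^\perp}A|$, where $P$ denotes orthogonal projection.

Let $\mu$ be a finite measure on $S^{n-1}$ whose support spans $\mathbb R^n$. The zonoid $Z_\mu=\int[0,u]\,d\mu(u)$ satisfies the standard formulas [S, §5.3]
$$|Z_\mu|=\frac1{n!}\int|\det(u_1,\dots,u_n)|\,d\mu^n,\qquad
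\sigma_{Z_\mu}(u_1,\dots,u_k)=\frac1{(n-k)!}\int|\det(u_1,\dots,u_n)|\,d\mu^{n-k}. \tag{2}$$
Write $\mathbb R^n=\bigoplus_\alpha W_\alpha$ with $\operatorname{supp}\mu\subset\bigcup_\alpha W_\alpha$ and with as many nonzero summands as possible. Correspondingly, $Z_\mu=\sum_\alpha Z^\alpha$ with $Z^\alpha\subset W_\alpha$.

**Theorem B.** If $0<|A|<\infty$ and $1\le k\le n-1$, then
$$\frac1{k!}\int\sigma_A(u_1,\dots,u_k)\,d\mu^k\ \ge\ \binom nk|Z_\mu|^{k/n}|A|^{1-k/n}, \tag{3}$$
with equality for $A=Z_\mu$.

For $k=1$, equality holds exactly when a dilate of $A$ agrees almost everywhere with a sum $\sum_\alpha A^\alpha$, $A^\alpha\subset W_\alpha$, in which:

- $A^\alpha$ is a translate of $Z^\alpha$ if $\dim W_\alpha\ge2$;
- $A^\alpha$ is any set of the same length as $Z^\alpha$ if $\dim W_\alpha=1$.

For convex $A$, (3) is a classical mixed volume inequality; Ball [Ba] used the case $k=1$ to extend the Loomis–Whitney inequality. For nonconvex sets, the Wulff inequality and Zhang's affine Sobolev inequality [Z] count each line according to its number of boundary crossings. In (3) each line is counted once, which is what Theorem A requires. Karasev, Petrunin and Plakhov [KPP] recently treated the rotation-invariant mean shadow of compact sets.

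**Corollary C.** For every bounded measurable $A$ with $|A|>0$, there is a zonoid $Z$ with $|Z|=|A|$ and $\sigma_Z(u)\le\sigma_A(u)$ for every $u$. Consequently, if $A$ is compact and $B$ is a ball of the same volume, then
$$\int_{S^{n-1}}|P_{u^\perp}A|^{-n}\,du\le\int_{S^{n-1}}|P_{u^\perp}B|^{-n}\,du. \tag{4}$$
Equality forces $A$ to be an ellipsoid up to a null set.

For convex bodies, (4) is Petty's projection inequality. Milman and Yehudayoff proved its analogue for projections of convex bodies of every dimension. They extended it to compact sets for one-dimensional projections, and left the other dimensions open [MY, §8.1]. Corollary C settles the hyperplane case, and hence the whole question in $\mathbb R^3$.

### 1.3 The k-plane transform

For $1\le k\le n-1$, let $Tf(y+N)=\int_{y+N}f$, where $N$ ranges over the Grassmannian $G_{n,k}$ with its invariant probability measure $dN$. Write
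$$\|Tf\|_q^q=\int_{G_{n,k}}\int_{N^\perp}|Tf(y+N)|^q\,dy\,dN.$$
For $1<q\le n+1$ put
$$\nu=\frac n{q-1},\qquad p=\frac{n+\nu}{k+\nu},\qquad b_d=\frac{\pi^{d/2}\,\Gamma(\nu/2)}{\Gamma((d+\nu)/2)}.$$
This $p$ is the exponent forced by scaling.

Baernstein and Loss [BL] conjectured in 1997 that $f_0=(1+|x|^2)^{-(k+\nu)/2}$ maximizes $\|Tf\|_q/\|f\|_p$. To my knowledge the previously established cases are:

- $q=2$, via Lieb's sharp Hardy–Littlewood–Sobolev inequality [BL];
- $k=2$ with $q$ an integer [BL];
- $q=n+1$, by Christ [C2] for $k=n-1$ and by Drouot [D] in general.

All of these have integer $q$, where a rearrangement inequality is available.

**Theorem D.** The conjectured sharp inequality
$$\|Tf\|_q\le\big(b_k^{\,n}/b_n^{\,k}\big)^{1/(n+\nu)}\|f\|_p, \tag{5}$$
with equality for $f_0$, holds in each of the following cases:

1. all $k$ and all real $q$ with $1<q\le1+n/2$;
2. $k\le n-2$, all $1<q\le n+1$, and radial $f$;
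3. $k\le n-2$ and all integers $2\le q\le n+1$.

### 1.4 Method

We transport once in $\mathbb R^n$ and then restrict the convex potential to every affine plane. This produces, simultaneously on all planes, weights of total mass at most one.

Transport proofs of sharp inequalities go back to Knothe and Gromov; see [Bar, CNV], and [CGS] for a Loomis–Whitney type inequality. The parametrization of a convex body by a gradient map in Section 3 follows Gromov and [ADM].

## 2. The restriction lemma

Let $\varphi:\mathbb R^n\to(-\infty,\infty]$ be convex, and let $\Omega$ be the interior of its domain. Call $x\in\Omega$ *regular* if $\varphi$ has a second-order Taylor expansion at $x$ with positive definite Hessian $S(x)$. Write $\xi(x)=\nabla\varphi(x)$. We use two standard facts [Br, M1, M2].

**(F1)** At a regular point $x$, the gradient is differentiable with derivative $S(x)$. The Legendre transform $\varphi^*$ has a second-order expansion at $\xi(x)$, with gradient $x$ and Hessian $S(x)^{-1}$. The gradient is injective on the regular set, and the area formula gives
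$$\int_{\rm regular}\rho(\xi)\det S\,dx\le\int\rho\qquad\text{for every Borel }\rho\ge0.$$

**(F2)** (Brenier–McCann.) For probability densities $F_1,F_2$ on $\mathbb R^n$, there is a convex $\varphi$ whose gradient pushes $F_1\,dx$ forward to $F_2\,d\xi$. Moreover, $F_1$-almost every $x$ is regular and satisfies
$$F_1(x)=F_2(\xi(x))\det S(x).$$

**Lemma 1.** Let $u_1,\dots,u_k$ be independent, and let $\rho$ be a probability density on $\mathbb R^k$. Put
$$w(x)=\rho(u_1\cdot\xi,\dots,u_k\cdot\xi)\,\det\big(\langle Su_i,u_j\rangle\big)_{i,j}$$
at regular points, and $w=0$ elsewhere. Then for every $y\in\mathbb R^n$,
$$\int_{\mathbb R^k}w\Big(y+\sum_i t_iu_i\Big)\,dt\le1.$$

*Proof.* The function $t\mapsto\varphi(y+\sum t_iu_i)$ is convex. It is regular wherever $\varphi$ is, with gradient $(u_i\cdot\xi)_i$ and Hessian $(\langle Su_i,u_j\rangle)$. Apply (F1) to it. ∎

## 3. Proof of Theorem B

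### The inequality

Both sides of (3) have the same homogeneity, so we may assume that $A$ is Borel and $|A|=|Z|$, where $Z=Z_\mu$.

Let $\gamma$ be the standard Gaussian density on $\mathbb R$, let $R$ be its distribution function, and let $g'=R$. Define $G(\xi)=\int g(u\cdot\xi)\,d\mu(u)$. Then
$$\nabla G(\xi)=\int R(u\cdot\xi)\,u\,d\mu\in Z,\qquad H(\xi):=D^2G(\xi)=\int\gamma(u\cdot\xi)\,u\otimes u\,d\mu>0.$$
The Cauchy–Binet formula gives, for $1\le l\le n$,
$$\textstyle\bigwedge^lH(\xi)=\displaystyle\frac1{l!}\int\prod_{i=1}^l\gamma(u_i\cdot\xi)\,(u_1\wedge\dots\wedge u_l)^{\otimes2}\,d\mu^l. \tag{6}$$
For independent $u_1,\dots,u_n$ we have $\int\prod_i\gamma(u_i\cdot\xi)\,d\xi=|\det(u_1,\dots,u_n)|^{-1}$. Taking $l=n$ in (6) and using (2), we obtain
$$\int_{\mathbb R^n}\det H(\xi)\,d\xi=|Z|. \tag{7}$$

Apply (F2) with $F_1=1_A/|A|$ and $F_2=\det H/|Z|$. Then
$$\det\big(H(\xi(x))S(x)\big)=1\quad\text{for a.e. }x\in A.$$

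Let $w_{u_1,\dots,u_k}$ be the weight of Lemma 1 for $\rho=\gamma^{\otimes k}$. Integrating over the planes that meet $A$ in positive measure gives
$$\int_Aw_{u_1,\dots,u_k}\,dx\le\sigma_A(u_1,\dots,u_k). \tag{8}$$

The matrix $HS$ is similar to a positive definite matrix. By (6) and the arithmetic–geometric mean inequality, almost everywhere on $A$,
$$\frac1{k!}\int w_{u_1,\dots,u_k}\,d\mu^k=\operatorname{tr}\textstyle\bigwedge^k(HS)\ \ge\ \displaystyle\binom nk\det(HS)^{k/n}=\binom nk. \tag{9}$$
Integrating (9) over $A$ and using (8) proves (3). Equality for $A=Z$ follows from (2).

### Equality for k = 1

The sets described in the theorem have volume $|Z|$ and satisfy $\sigma_A=\sigma_Z$ on $\operatorname{supp}\mu$. Hence they give equality.

Conversely, suppose equality holds and $|A|=|Z|$. Equality in (9) gives
$$H(\xi(x))S(x)=I$$
on a set $A_0\subset A$ of regular points of full measure. Equality holds in (8) for $\mu$-almost every $u$.

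The map $\nabla G$ is a diffeomorphism onto an open convex set [R, Theorem 26.5]. This set lies in $Z$ and has volume $|Z|$ by (7), so it equals $\operatorname{int}Z$. The map $Y=\nabla G\circ\nabla\varphi$ therefore pushes Lebesgue measure on $A$ forward to Lebesgue measure on $Z$.

**Step 1: $\nabla\varphi$ is locally Lipschitz.** The set $\xi(A_0)$ has full measure in $\mathbb R^n$. Hence $\varphi^*$ is finite everywhere and, by (F1), has pointwise Hessian $H$ almost everywhere. The distributional Hessian of a convex function dominates its pointwise Hessian, so $\varphi^*-G$ is convex.

Let $x,x'$ lie in a compact subset of $\Omega$, with subgradients $\xi,\xi'$ of $\varphi$. These subgradients are bounded. Monotonicity of $\partial(\varphi^*-G)$ gives
$$\langle x-x',\xi-\xi'\rangle\ge\langle\nabla G(\xi)-\nabla G(\xi'),\xi-\xi'\rangle\ge c\,|\xi-\xi'|^2, \tag{10}$$
where $c>0$ depends on the compact set. Thus $\nabla\varphi$ exists and is locally Lipschitz throughout $\Omega$.

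Put $U=\nabla\varphi^*\circ(\nabla G)^{-1}$. This map is defined almost everywhere on $\operatorname{int}Z$ and is locally bounded. It has pointwise derivative $I$ almost everywhere, and $U(Y(x))=x$ on $A_0$.

**Step 2: $U$ maps chords into parallel lines.** Fix $u$ giving equality in (8). Almost every line $\ell=y+\mathbb Ru$ that meets $A$ in positive length satisfies
$$|\ell\cap(A\setminus A_0)|=0,\qquad\int_{A\cap\ell}w_u=1.$$

On the interval $\ell\cap\Omega$ write $\xi(t)=\nabla\varphi(y+tu)$. The function $r(t)=R(u\cdot\xi(t))$ is nondecreasing and locally Lipschitz, with values in $(0,1)$. On $A_0$ its derivative is $w_u$, whose integral over $A\cap\ell$ is already $1$. So $r'=0$ almost everywhere off $A$, and $r$ tends to $0$ and $1$ at the two ends of the interval.

By (10), $c|\xi'|^2\le u\cdot\xi'$ locally, so $\xi'=0$ almost everywhere off $A$. On $A_0$ we have $H\xi'=HSu=u$. Therefore
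$$\frac d{dt}Y(y+tu)=1_A(y+tu)\,u\quad\text{a.e.} \tag{11}$$

Since $|\xi(t)|\to\infty$ at both ends, $Y$ traverses an entire chord of $\operatorname{int}Z$ parallel to $u$. By (11), this chord has length $|A\cap\ell|$, and almost all of it lies in $Y(A_0\cap\ell)$. Thus $U$ maps almost every point of the chord into $\ell$.

These chords cover almost all of $Z$, because $Y$ preserves measure. Hence $\partial_u(P_{u^\perp}U)=0$ in the sense of distributions. By continuity in $u$, this holds for all $u\in\operatorname{supp}\mu$.

**Step 3: rigidity.** Let $U_\varepsilon$ be a mollification of $U$, defined on an inner parallel body of $Z$. Every $u\in\operatorname{supp}\mu$ is an eigenvector of $DU_\varepsilon(z)$. By maximality of the splitting, $DU_\varepsilon(z)$ acts on each $W_\alpha$ as a scalar $a_\alpha(z)$. So the $W_\alpha$-component $U^\alpha_\varepsilon$ depends only on the $W_\alpha$-component $z^\alpha$ of $z$.

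If $\dim W_\alpha\ge2$, then for distinct coordinates $i,j$ on $W_\alpha$,
$$\partial_ia_\alpha=\partial_i\partial_j(U_\varepsilon)_j=\partial_j\partial_i(U_\varepsilon)_j=0.$$
Let $\varepsilon\to0$. We obtain $U(z)=\sum_\alpha U^\alpha(z^\alpha)$ almost everywhere, with $U^\alpha$ affine whenever $\dim W_\alpha\ge2$. Since $DU=I$ almost everywhere, these affine maps are translations.

Finally, $U$ pushes Lebesgue measure on the product set $Z$ forward to Lebesgue measure on $A$. Hence $A=\sum_\alpha A^\alpha$ almost everywhere, and $A^\alpha$ is a translate of $Z^\alpha$ when $\dim W_\alpha\ge2$. When $\dim W_\alpha=1$, the equality of chord lengths in Step 2 gives $|A^\alpha|=|Z^\alpha|$. ∎

## 4. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** Maximize $V$ on the simplex $\{\lambda\ge0:\lambda\cdot e=1\}$. The maximum is positive. After rescaling $\lambda$, the first-order conditions read
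$$V(\lambda)>0,\qquad\partial_jV(\lambda)\le e_j,\quad\text{with equality if }\lambda_j>0. \tag{12}$$
For any $\lambda\ge0$ satisfying (12), Euler's identity gives $\lambda\cdot e=nV(\lambda)$.

Let $|E_j|\le e_j$ and $A=\bigcap_jL_j^{-1}E_j$. Then $|A|=\Lambda(\mathbf E)$ and $\sigma_A(v_j)\le e_j$. For any $\lambda'\ge0$ with $V(\lambda')>0$, apply Theorem B with $k=1$ and $\mu=\sum_j\lambda'_j|v_j|\,\delta_{v_j/|v_j|}$. Applied first to bounded subsets of $A$, it gives
$$nV(\lambda')^{1/n}|A|^{1-1/n}\le\sum_j\lambda'_j\sigma_A(v_j)\le\lambda'\cdot e. \tag{13}$$

*Part 1.* Taking $\lambda'=\lambda$ in (13) gives $|A|\le V(\lambda)$. This value is attained by any convex sets $E_j\supset L_jZ_\lambda$ of measures $e_j$. Hence $\Theta(e)=V(\lambda)$ for every $\lambda$ satisfying (12). The formula for $\Theta$ follows from (13), which is an equality at $\lambda'=\lambda$ for a maximizer.

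If $|A|=V(\lambda)$, then $A$ is an equality case of Theorem B. We record the consequence.

(∗) *If $|A|=V(\lambda)$, and either $A$ is convex or $\{v_j:\lambda_j>0\}$ is irreducible, then $A$ is a translate of $Z_\lambda$ up to a null set.*

*Part 2.* We have $\nabla V(\lambda)\le e$ and $\Theta(\nabla V(\lambda))=V(\lambda)=\Theta(e)$. So admissibility forces $e=\nabla V(\lambda)$.

Conversely, let $e=\nabla V(\lambda)$, and suppose $e'\le e$ has $\Theta(e')=\Theta(e)$. Apply (∗) to a convex maximizer for $e'$. This gives $e'_j\ge|L_jZ_\lambda|=e_j$, so $e$ is admissible.

For such $e$, whenever $A=Z_\lambda+x$ almost everywhere, each $E_j$ contains almost all of $L_j(Z_\lambda+x)$ and has the same measure. Thus (1) follows from (∗).

*Part 3.* The first assertion follows from (∗) in the same way. For the second, consider $\mathcal O=\nabla V((0,\infty)^m)$. By Part 2 and continuity, $\mathcal O$ is dense in the admissible set.

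If $\nabla V(\lambda)=\nabla V(\lambda')$ with $\lambda,\lambda'\in(0,\infty)^m$, then $Z_{\lambda'}$ is a translate of $Z_\lambda$ by (∗). Comparing the edges parallel to $v_j$ gives $\lambda'_j=\lambda_j$. So $\nabla V$ is injective on $(0,\infty)^m$, and $\mathcal O$ is open by invariance of domain. ∎

**Proof of Corollary C.** Let $D\subset S^{n-1}$ be a finite set containing the coordinate directions. Let $\mathcal Z_D$ be the set of origin-symmetric zonoids $Z$ with $|Z|=|A|$ and $\sigma_Z\le\sigma_A$ on $D$.

Apply Theorem A to the projections $P_{u^\perp}$, $u\in D$, with $e_u=\sigma_A(u)$. Since $\Theta(e)\ge|A|$, centering and shrinking the optimal zonotope shows that $\mathcal Z_D\ne\emptyset$.

The central chord of $Z\in\mathcal Z_D$ in a coordinate direction $u$ is the longest in that direction, so its length is at least $|A|/\sigma_A(u)$. Thus $Z$ contains a fixed cross-polytope. Its volume is fixed, so its diameter is bounded. By Blaschke's selection theorem, $\mathcal Z_D$ is compact. The sets $\mathcal Z_D$ have the finite intersection property, and any $Z$ in their intersection is as required.

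Inequality (4) now follows from Petty's inequality for the convex body $Z$, in which equality holds only for ellipsoids [S, §10.9].

If equality holds in (4), then $Z$ is an ellipsoid and $\sigma_A=\sigma_Z$ almost everywhere. An ellipsoid is a translate of $Z_\mu$ for a measure $\mu$ with positive density. So $A$ gives equality in (3) for this $\mu$ and $k=1$. By Theorem B, $A$ is a translate of $Z$ up to a null set. ∎

## 5. Proof of Theorem D

Beta integrals give
$$b_d=\int_{\mathbb R^d}(1+|x|^2)^{-(d+\nu)/2}dx=\int_{|\eta|<1}(1-|\eta|^2)^{\nu/2-1}d\eta.$$
Hence $\|f_0\|_p^p=b_n$ and $Tf_0(y+N)=b_k(1+|y|^2)^{-\nu/2}$ for $y\in N^\perp$. Integrating, $\|Tf_0\|_q^q=b_k^{q-1}b_n$. So $f_0$ gives equality in (5).

### Part 1

For a positive definite matrix $M$, let $M_N$ be the restriction of its quadratic form to $N$. We use the classical identity
$$\int_{G_{n,k}}(\det M_N)^{-n/2}\,dN=(\det M)^{-k/2}. \tag{14}$$
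To verify it, identify the tangent space of $G_{n,k}$ at $N$ with $\operatorname{Hom}(N,\mathbb R^n/N)$. The diffeomorphism $N\mapsto M^{1/2}N$ then has Jacobian $(\det M)^{k/2}(\det M_N)^{-n/2}$, whose integral is $1$.

Let $\rho_d(\eta)=b_d^{-1}(1-|\eta|^2)^{\nu/2-1}$ on the unit ball of $\mathbb R^d$. Assume $f\ge0$ and $\|f\|_p=1$. Use (F2) to transport $f^p$ to $\rho_n$. After changing $f$ on a null set, every point where $f>0$ is regular, has $|\xi|<1$, and satisfies
$$b_nf^p=(1-|\xi|^2)^{\nu/2-1}\det S. \tag{15}$$

By Lemma 1, the weight $w_N=\rho_k(P_N\xi)\det S_N$ has integral at most $1$ on every translate of $N$. Hölder's inequality on the plane gives
$$\Big(\int_{y+N}f\Big)^q\le\int_{(y+N)\cap\{f>0\}}f^q\,w_N^{1-q}.$$
Consequently,
$$\|Tf\|_q^q\le\int_{\{f>0\}}f(x)^q\int_{G_{n,k}}w_N(x)^{1-q}\,dN\,dx. \tag{16}$$

Fix $x$, and put $Q=I-\xi\otimes\xi$ and $\theta=2/\nu$. The hypothesis $q\le1+n/2$ says exactly that $\theta\le1$. Since $\det Q_N=1-|P_N\xi|^2$ and $q-1=n/\nu$,
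$$w_N^{1-q}=b_k^{n/\nu}\,\big[(\det Q_N)^{-n/2}\big]^{1-\theta}\,\big[(\det S_N)^{-n/2}\big]^{\theta}.$$
Apply Hölder's inequality on the Grassmannian, then (14) and (15):
$$\int w_N^{1-q}\,dN\le b_k^{n/\nu}(1-|\xi|^2)^{-k(1-\theta)/2}(\det S)^{-k\theta/2}=b_k^{n/\nu}(b_nf^p)^{-k/\nu}.$$
Since $q-pk/\nu=p$, inequality (16) yields $\|Tf\|_q^q\le(b_k^n/b_n^k)^{1/\nu}$. As $q\nu=n+\nu$, this is (5). ∎

### Part 2

For real $a,b,c>0$ put
$$p=\frac{a+b+c}{b+c},\qquad q=\frac{a+b+c}c,\qquad Jg(s)=\int_0^\infty g(s+t)\,t^{b-1}dt.$$

**Lemma 2.** If $\max(a,c)\ge1$, then $g_0(r)=(1+r)^{-b-c}$ maximizes
$$\|Jg\|_{L^q(s^{a-1}ds)}\big/\|g\|_{L^p(r^{a+b-1}dr)}.$$

Writing $f(x)=g(|x|^2)$ turns (5) into this statement with $(a,b,c)=\big(\frac{n-k}2,\frac k2,\frac\nu2\big)$. So the lemma proves Part 2.

*Proof.* **The case $c\ge1$.** By approximation, take $g$ positive and continuous. Normalize it by $\int g^pr^{a+b-1}dr=B(a+b,c)$, where $B$ is the beta function. Define an increasing bijection $\Phi:(0,\infty)\to(0,1)$ by
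$$g^p=(\Phi/r)^{a+b-1}(1-\Phi)^{c-1}\Phi'.$$

Write $r=s+t$ and $\beta=t/r$. For fixed $s$, the function $\eta=\beta\Phi(r)$ increases from $0$ to $1$ as $t$ increases. Substituting it into $\int_0^1\eta^{b-1}(1-\eta)^{c-1}d\eta$ shows that
$$w=(\Phi/r)^{b-1}(1-\beta\Phi)^{c-1}\big((1-\beta)\Phi/r+\beta\Phi'\big)$$
satisfies $\int_0^\infty w\,t^{b-1}dt=B(b,c)$.

Put $dm=(1-\beta)^{a-1}\beta^{b-1}d\beta$. Hölder's inequality in $t$ gives
$$\int(Jg)^qs^{a-1}ds\le B(b,c)^{q-1}\int_0^\infty g^qr^{a+b-1}\int_0^1w^{1-q}\,dm\,dr.$$
For $X,X'>0$ we have the identity
$$\int_0^1\big((1-\beta)X+\beta X'\big)^{-a-b}dm=B(a,b)\,X^{-a}X'^{-b}.$$
Apply it with $(X,X')=(1,1-\Phi)$ and with $(X,X')=(\Phi/r,\Phi')$. Since $q-1=(a+b)/c$, Hölder's inequality with weights $1-1/c$ and $1/c$ gives
$$\int_0^1w^{1-q}dm\le B(a,b)\big[(\Phi/r)^{a+b-1}(1-\Phi)^{c-1}\Phi'\big]^{-b/c}=B(a,b)\,g^{p-q}.$$
Thus
$$\int(Jg)^qs^{a-1}ds\le B(b,c)^{q-1}B(a,b)B(a+b,c).$$
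The function $g_0$ has the required normalization, and $Jg_0=B(b,c)(1+s)^{-c}$. It attains this bound because $B(b,c)B(a,b+c)=B(a,b)B(a+b,c)$.

**The case $a\ge1$.** The norm of $J$ is the norm of the bilinear form
$$\iint_{0<s<r}g(r)h(s)\,s^{a-1}(r-s)^{b-1}\,ds\,dr$$
on $L^p(r^{a+b-1}dr)\times L^{q'}(s^{a-1}ds)$, where $q'=(a+b+c)/(a+b)$. When $c\ge1$, the first case shows that the pair $g_0$, $h_0=(1+s)^{-a-b}$ is extremal.

Substitute $(s,r)\mapsto(1/r,1/s)$ and set
$$\tilde g(r)=r^{-a-b}h(1/r),\qquad\tilde h(s)=s^{-b-c}g(1/s).$$
This carries the form and both norms for $(a,b,c)$ exactly to those for $(c,b,a)$. It also carries $(g_0,h_0)$ to the corresponding pair for $(c,b,a)$. So the case $a\ge1$ follows from the case $c\ge1$. ∎

### Part 3

For integers $2\le q\le n+1$ and $f\ge0$, it is known that $\|Tf\|_q\le\|Tf^*\|_q$, where $f^*$ is the symmetric decreasing rearrangement [C1, BL].

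We recall why. With $l=\min(k,q-1)$, the Blaschke–Petkantschin formula writes $\|Tf\|_q^q$ as a positive superposition of integrals
$$\int\prod_{i=1}^qf\Big(\sum_{j=0}^la_{ij}x_j\Big)\,\Delta(x_0,\dots,x_l)^{\max(q,k+1)-n-1}\,dx_0\cdots dx_l.$$
Here the $a_{ij}$ are scalars and $\Delta$ is the volume of the simplex. The exponent of $\Delta$ is nonpositive, and $\Delta$ is even and convex as a function of the components of the $x_j$ along any fixed direction. By [BLL], these integrals do not decrease under Steiner symmetrization.

Part 3 therefore follows from Part 2. ∎

## 6. What remains open

Theorem A covers all data of corank one. It does not cover the corank-two model $\mathbb R^4\to\mathbb R^2$ studied in [CM]. Theorem D leaves open the range $1+n/2<q<n+1$ when $q$ is not an integer, and when $k=n-1\ge3$.

## References

- [ADM] S. Alesker, S. Dar, V. Milman, *A remarkable measure preserving diffeomorphism between two convex bodies in $\mathbb R^n$*, Geom. Dedicata 74 (1999).
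- [BL] A. Baernstein II, M. Loss, *Some conjectures about $L^p$ norms of $k$-plane transforms*, Rend. Sem. Mat. Fis. Milano 67 (1997).
- [Ba] K. Ball, *Shadows of convex bodies*, Trans. Amer. Math. Soc. 327 (1991).
- [Bar] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
- [BT] B. Bollobás, A. Thomason, *Projections of bodies and hereditary properties of hypergraphs*, Bull. London Math. Soc. 27 (1995).
- [BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, *A general rearrangement inequality for multiple integrals*, J. Funct. Anal. 17 (1974).
- [Br] Y. Brenier, *Polar factorization and monotone rearrangement of vector-valued functions*, Comm. Pure Appl. Math. 44 (1991).
- [Bu] A. Burchard, *Cases of equality in the Riesz rearrangement inequality*, Ann. of Math. 143 (1996).
- [CGS] S. Campi, P. Gronchi, P. Salani, *A proof of a Loomis–Whitney type inequality via optimal transport*, J. Math. Anal. Appl. 471 (2019).
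- [C1] M. Christ, *Estimates for the $k$-plane transform*, Indiana Univ. Math. J. 33 (1984).
- [C2] M. Christ, *Extremizers of a Radon transform inequality*, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton, 2014.
- [CM] M. Christ, D. Maldague, *A symmetrization inequality shorn of symmetry*, arXiv:1810.06091.
- [CO] M. Christ, K. O'Neill, *Maximizers of Rogers–Brascamp–Lieb–Luttinger functionals in higher dimensions*, arXiv:1712.00109.
- [CNV] D. Cordero-Erausquin, B. Nazaret, C. Villani, *A mass-transportation approach to sharp Sobolev and Gagliardo–Nirenberg inequalities*, Adv. Math. 182 (2004).
- [D] A. Drouot, *Sharp constant for a $k$-plane transform inequality*, Anal. PDE 7 (2014).
- [KPP] R. Karasev, A. Petrunin, A. Plakhov, *An isoperimetric inequality for mean shadow*, arXiv:2606.10608.
- [M1] R. McCann, *Existence and uniqueness of monotone measure-preserving maps*, Duke Math. J. 80 (1995).
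- [M2] R. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).
- [MY] E. Milman, A. Yehudayoff, *Sharp isoperimetric inequalities for affine quermassintegrals*, J. Amer. Math. Soc. 36 (2023); arXiv:2005.04769.
- [R] R. T. Rockafellar, *Convex Analysis*, Princeton, 1970.
- [S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge, 2014.
- [Z] G. Zhang, *The affine Sobolev inequality*, J. Differential Geom. 53 (1999).
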